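\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Katz's conjecture for $A$-hypergeometric systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beukers, and later Adolphson and Sperber, showed that homogeneous nonresonant $A$-hypergeometric systems with rational parameters come from geometry, and deduced Grothendieck's $p$-curvature conjecture for them from a theorem of N. Katz. That theorem does not apply to arbitrary subquotients of tensor powers, which are what determine the differential Galois group. We treat the whole tensor category of an $A$-hypergeometric system, for every $A$ and every complex parameter. We determine which of its irreducible objects come from geometry, and we prove the $p$-curvature conjecture for all of its objects. It follows that the Lie algebra of the differential Galois group is generated by the $p$-curvatures, as Katz conjectured. The system may be resonant or confluent.
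\end{abstract}
\maketitle

\section{Introduction}

Fix a set $A=\{a^{(1)},\dots,a^{(N)}\}$ of generators of the group $\Z^n$ and a vector $\alpha\in\C^n$. Denote by $L\subseteq\Z^N$ the group of relations among the $a^{(j)}$, and by $l_+,l_-\in\Z_{\geq0}^N$ the positive and negative parts of $l\in L$. In the Weyl algebra $\mathcal D=\C\langle\lambda_1,\dots,\lambda_N,\partial_1,\dots,\partial_N\rangle$ put
\[ \Box_l=\partial^{l_+}-\partial^{l_-},\qquad E_i=\sum_{j=1}^N a^{(j)}_i\lambda_j\partial_j. \]
The {\it $A$-hypergeometric system\/} $\M_\alpha$ is the quotient of $\mathcal D$ by the left ideal generated by the $\Box_l$ and the $E_i-\alpha_i$.

Let $\Delta$ be the convex hull of $A\cup\{0\}$. The letter $\sigma$ will always denote a face of $\Delta$ that does not contain the origin. Set
\begin{equation}
f_\sigma=\sum_{a^{(j)}\in\sigma}\lambda_jx^{a^{(j)}},
\end{equation}
and let $U\subseteq\C^N$ be the set of $\lambda$ for which no $f_\sigma$ has a critical point on $(\C^\times)^n$. This is a dense open set, stable under scalar multiplication, and $\M_\alpha$ restricts to a connection on it \cite[Section 3]{A}.

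Throughout, $Y$ is a smooth connected quasi-projective complex variety, and a {\it connection\/} is a vector bundle with integrable connection. We write $\langle\M\rangle$ for the category of subquotients of finite direct sums of the connections $\M^{\otimes a}\otimes(\M^\vee)^{\otimes b}$. Any connection has a model over a finitely generated subring $R\subseteq\C$. It has {\it vanishing $p$-curvature\/} (resp.\ is {\it globally nilpotent\/}) if its $p$-curvature is zero (resp.\ nilpotent) at all closed points of a dense open subset of ${\rm Spec}\,R$. Grothendieck conjectured that a connection with vanishing $p$-curvature has a finite differential Galois group, i.e., a full set of algebraic solutions.

Katz \cite{K3} proposed a stronger statement for each $\M$. Let $\mathfrak g\subseteq\End(\M\otimes\C(Y))$ be the Lie algebra of the generic differential Galois group. Its reductions contain the $p$-curvatures for almost all $p$. {\it Katz's conjecture\/} asserts that $\mathfrak g$ is the smallest algebraic Lie algebra with this property. By the proof of \cite[Theorem 10.2]{K3}, it holds for $\M$ as soon as Grothendieck's conjecture holds for every object of $\langle\M\rangle$.

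Beukers \cite{B} and Adolphson and Sperber \cite{AS} proved Grothendieck's conjecture for $\M_\alpha$ itself when $A$ lies in a hyperplane missing the origin and $\alpha$ is rational and nonresonant. They used Katz's theorem \cite{K2}, which covers Gauss--Manin connections and the pieces cut out of them by finite groups of automorphisms. Two obstacles appear when one passes to $\langle\M_\alpha\rangle$. First, for general $A$ and $\alpha$ the system does not come from geometry, although some objects of $\langle\M_\alpha\rangle$ do. Second, Grothendieck's conjecture is open for arbitrary subquotients of Gauss--Manin connections (see \cite[Section 1]{EG}). Andr\'e \cite{An2} obtained it assuming that a motivic Galois group is connected, and Esnault and Groechenig \cite{EG} obtained it for local systems that are singled out by their local monodromy and the dimension of their deformation space.

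Our first theorem removes the first obstacle. We say that an irreducible connection on $Y$ {\it comes from geometry\/} if it is a direct summand of $H^w_{\rm DR}(Z/Y)$ for some $w$ and some smooth projective $Z\to Y$. (Unlike \cite{AS}, we do not require the summand to be cut out by a finite group.)

\begin{theorem}
Let $\phi:Y\to U$ be any morphism and let $\N$ be an irreducible object of $\langle\phi^*\M_\alpha\rangle$. The following are equivalent:

{\rm (a)} $\N$ comes from geometry;

{\rm (b)} $\N$ is globally nilpotent;

{\rm (c)} on every smooth curve mapping to $Y$, $\N$ has regular singular points and quasi-unipotent local monodromy.
\end{theorem}

The implication (b)$\Rightarrow$(a) is the Bombieri--Dwork conjecture for these connections.

To deal with the second obstacle we study Hodge classes on toric hypersurfaces. Let $h=\sum_b c_bx^b$ be a Laurent polynomial with coefficients in $\mathcal O(Y)$. Call $h$ {\it nondegenerate\/} if, at each point of $Y$ and for each face of the Newton polytope of $h$ (the polytope itself included), the corresponding part of $h$ is nonzero and defines a smooth, possibly empty, hypersurface of the torus. Choose a smooth projective toric variety $P$ whose fan refines the normal fan of this polytope. The closure of $\{h=0\}$ in $P\times Y$ is then smooth and projective over $Y$, and its fibers meet the torus orbits transversally \cite{Kh}. We call it a {\it compactification\/} of $h$.

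A {\it branch\/} on $Y$ consists of a smooth projective curve $\bar C$, a point $0\in\bar C$, and a morphism to $Y$ from a dense open set $C\subseteq\bar C\setminus\{0\}$. Let $w(b)\in\Z\cup\{\infty\}$ be the order of $c_b$ at $0$. We say that $h$ is {\it simplicial\/} along the branch if, for every real vector $v$, the exponents $b$ that minimize $\langle v,b\rangle+w(b)$ are affinely independent.

\begin{theorem}
Let $h_1,\dots,h_e$ be nondegenerate Laurent polynomials over $Y$, in disjoint sets of variables, and let $Z\to Y$ be the fiber product of their compactifications. Suppose that they are all simplicial along some branch. Then for $y$ outside a countable union of proper closed subvarieties of $Y$, every Hodge class on every power of $Z_y$ is motivated in the sense of Andr\'e \cite{An1}.
\end{theorem}

In particular, the motivic Galois group of such a fiber equals its Mumford--Tate group and so is connected.

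We say that $\phi:Y\to U$ {\it reaches a cusp\/} if there is a branch on $Y$ along which all the $\phi^*f_\sigma$ are simplicial. The identity map of $U$ reaches a cusp: take $\lambda_j=c_js^{w_j}$, with $c\in U$ and $w\in\Z^N$ generic. Theorems 1.2 and 1.3 lead to our main result.

\begin{theorem}
For every $A$ and every $\alpha\in\C^n$, each object of $\langle\M_\alpha\rangle$ with vanishing $p$-curvature has a finite differential Galois group. Hence Katz's conjecture holds for $\M_\alpha$.

Both assertions also hold for $\phi^*\M_\alpha$ if $\phi:Y\to U$ reaches a cusp, or if $\phi(Y)\not\subseteq\Xi$, where $\Xi$ is a countable union of proper closed subvarieties of $U$ that depends only on $A$.
\end{theorem}

\begin{corollary}
Let $F$ be a polynomial, with coefficients in $\C(\lambda)$, in local solutions of $\M_\alpha$ and their derivatives. Then $F$ is algebraic if and only if the connection over $\C(\lambda)$ spanned by $F$ and its derivatives has vanishing $p$-curvature.
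\end{corollary}

{\bf Remark.} We do not know how to remove the hypothesis on $\phi$ in Theorem 1.4, and we do not settle Grothendieck's conjecture for summands of arbitrary Gauss--Manin connections.

Several of the ideas used below are borrowed. Proposition 2.1 combines a Gr\"obner deformation, as in \cite{SST}, with the comparison of de Rham complexes in \cite{AS}. The passage to torsion characters in Proposition 2.2 is modeled on the theory of jump loci, due to Simpson \cite{S} and, in $\ell$-adic form, to Esnault and Kerz \cite{EK}. The degeneration in Section 3 is that of Viro's patchworking (see \cite[Chapter 11]{GKZ}). Proposition 4.1 is Andr\'e's extension \cite{An2} of Katz's argument; we include a proof of the version that we need.

\section{Proof of Theorem 1.2}

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are theorems of Katz \cite[5.10, 10.0, 13.0]{K1}. We reduce (c)$\Rightarrow$(a) to two propositions about local systems.

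Call $\pi:X\to Y$ {\it good\/} if $X$ is the complement of a relative simple normal crossing divisor in a smooth projective $Y$-scheme, which may be disconnected. Suppose that units $u_1,\dots,u_m\in\mathcal O(X)^\times$ are given. For $t\in(\C^\times)^m$, let $\mathbb K_t$ be the pullback by $(u_1,\dots,u_m)$ of the rank-one local system on $(\C^\times)^m$ with monodromy $t$. Put
\[ \LL_t=\bigoplus_iR^i\pi_*\mathbb K_t,\qquad \LL_t^{a,b}=\LL_t^{\otimes a}\otimes(\LL_t^\vee)^{\otimes b}. \]
These are local systems on $Y$.

For a face $\sigma$, let $r$ be the rank of the lattice generated by $A\cap\sigma$. Since $\sigma$ lies in a hyperplane missing the origin, this lattice has a basis in which each element of $A\cap\sigma$ has last coordinate $1$. In the corresponding variables,
\[ f_\sigma=x_rg_\sigma(x_1,\dots,x_{r-1}). \]
By the definition of $U$, the polynomial $g_\sigma$ is nondegenerate over $U$. So the open set $V_\sigma\subseteq(\C^\times)^{r-1}\times U$ where $g_\sigma\neq0$ is good over $U$. We write $\LL_{\sigma,t}$ for the local system attached to $V_\sigma$ and the units $x_1,\dots,x_{r-1},g_\sigma$.

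\begin{proposition}
Every nontrivial composition factor of the local system of horizontal sections of $\M_\alpha$ on $U$ is a composition factor of some $\LL_{\sigma,t}$.
\end{proposition}

\begin{proposition}
Let $X\to Y$ be good and let $\V$ be an irreducible subquotient of $\LL_t^{a,b}$. If $\V$ has quasi-unipotent local monodromy on every smooth curve mapping to $Y$, then $\V$ is a subquotient of $\LL_{t'}^{a,b}$ for some torsion point $t'$.
\end{proposition}

Assume these for the moment, and let $\N$ satisfy (c). Since $\N$ is regular, its local system $\V$ is irreducible. By Proposition 2.1, $\V$ is a subquotient of some $\LL_t^{a,b}$, where $X$ is the disjoint union of $Y$ and finitely many of the $V_\sigma\times_UY$, and each unit is extended by $1$ to the other components. By Proposition 2.2 we may assume that $t^D=1$ for some $D\geq1$.

For such $t$, the sheaf $\mathbb K_t$ on $V_\sigma$ is a summand of the direct image of the constant sheaf on the finite \'etale cover defined by
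\[ h_{\sigma,D}=x_r^Dg_\sigma(x_1^D,\dots,x_{r-1}^D)-1=0. \]
The face polynomials of $h_{\sigma,D}$ are $-1$, $f_{\sigma'}(x^D)$ and $f_{\sigma'}(x^D)-1$, where $\sigma'$ runs over the faces of $\sigma$. As the $f_{\sigma'}$ have no critical points, $h_{\sigma,D}$ is nondegenerate over $U$. Fix a compactification of it. Its intersection with the closure of a torus orbit is a compactification of a face polynomial, which we divide by a monomial and regard as a function on that orbit.

Let $Z_D\to U$ be the fiber product of all these intersections that are nonempty, for all $\sigma$. By the weight spectral sequence, each composition factor of $\LL_{\sigma,t}$ occurs in the cohomology of $Z_D$. That cohomology is self-dual, and it is semisimple by \cite[4.2.6]{D2}. The K\"unneth formula and the Riemann--Hilbert correspondence \cite{D1} now show that, for some $w$ and some fiber power $Z_D^k$,
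\begin{equation}
\N\ \text{ is a direct summand of }\ H^w_{\rm DR}(Z_D^k\times_UY/Y).
\end{equation}
This proves (a).

\begin{proof}[Proof of Proposition $2.1$]
We first degenerate to a system that involves only the faces $\sigma$. Write $|l_\pm|$ for the sum of the coordinates of $l_\pm$. For $l\in L$ with $|l_+|\geq|l_-|$ put
\[ \Box_l(\tau)=\partial^{l_+}-\tau^{|l_+|-|l_-|}\partial^{l_-}. \]
Let $\M(\tau)$ be the quotient of $\mathcal D[\tau]$ by the left ideal generated by these operators and the $E_i-\alpha_i$. Where $\tau\neq0$, it is the pullback of $\M_\alpha$ under $(\lambda,\tau)\mapsto\tau\lambda$.

The principal symbols of the $\Box_l(\tau)$ are polynomials in $\xi_1,\dots,\xi_N$ that do not involve $\tau$. They define the cone $W$ over the hyperplane section at infinity of the projective toric variety of $A\cup\{0\}$. Thus $W$ is the union of the origin and the torus orbits
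\[ O_\sigma=\{\xi\mid \xi_j=x^{a^{(j)}}\text{ if }a^{(j)}\in\sigma,\ \xi_j=0\text{ otherwise},\ x\in(\C^\times)^n\} \]
(compare \cite[Section 3]{A}). On $O_\sigma$ the symbol of $E_i$ equals $x_i\,\partial f_\sigma/\partial x_i$. Over $U$, therefore, the only common zero of all the symbols is $\xi=0$, and $\M(\tau)$ is a coherent sheaf on $U\times\mathbb A^1$.

Let $\M'$ be its quotient by the $\tau$-torsion. The sheaf $\M'/\tau\M'$ is coherent and carries a connection, so it is locally free on $U$. Since $\tau$ is not a zero divisor on $\M'$, the sheaf $\M'$ is locally free too. It is thus a holomorphic family of connections on $U$. For $\tau\neq0$ they all have the monodromy of $\M_\alpha$, because the connected group $\C^\times$ preserves $U$. By continuity of traces, the connection at $\tau=0$ has the same composition factors of monodromy. That connection is a quotient of
\[ \M_0=\mathcal D\Big/\Big(\sum_l\mathcal D\,\Box_l(0)+\sum_i\mathcal D(E_i-\alpha_i)\Big). \]

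Now view $\mathcal D$ as the ring of differential operators on $\xi$-space, with $\xi_j=\partial_j$ and $\partial/\partial\xi_j=-\lambda_j$. Up to sign and additive constants, the $E_i$ are the vector fields of the torus action. The module $\M_0$ is supported on $W$, and it is holonomic because $W$ has finitely many orbits. It is spanned by joint eigenvectors of the $E_i$, and hence so is each simple subquotient $\mathcal S$. The support of $\mathcal S$ is therefore the closure of one orbit. If this orbit is the origin, then $\mathcal S$ is the trivial connection $\C[\lambda]$.

Suppose that the orbit is $O_\sigma\cong(\C^\times)^r$. By Kashiwara's equivalence, $\mathcal S$ determines a simple $\mathcal D$-module on $O_\sigma$. This module contains a joint eigenvector of the invariant vector fields, so it is $\mathcal O\cdot x^\gamma$ for some $\gamma\in\C^r$. By adjunction, $\mathcal S$ embeds in the direct image of $\mathcal O\cdot x^\gamma$. Computed through the graph of $O_\sigma\to\C^N$, this direct image is the top cohomology of the complex $\Omega^\bullet$ of relative forms of $\C[\lambda][x_1^{\pm1},\dots,x_r^{\pm1}]$ over $\C[\lambda]$, with differential
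\[ d+\sum_{i=1}^r\gamma_i\frac{dx_i}{x_i}\wedge{}+df_\sigma\wedge{}, \]
on which $\partial_j$ acts as $\partial_j+\partial f_\sigma/\partial\lambda_j$.

Translating $\gamma$ by an element of $\Z^r$ gives an isomorphic complex, so we may assume that $\gamma_r\notin\Z$ or $\gamma_r=1$. Write forms in terms of the $dx_i/x_i$, and let $\Omega^\bullet_+$ be the subcomplex involving only nonnegative powers of $x_r$. Filter $\Omega^\bullet/\Omega^\bullet_+$ by the exponent $\nu<0$ of $x_r$. On the $\nu$-th graded piece, contraction with $x_r\,\partial/\partial x_r$ is a homotopy from $0$ to multiplication by $\gamma_r+\nu$. So this piece is acyclic unless $\gamma_r=1$ and $\nu=-1$. In that case the $\partial_j$ act on it by ordinary differentiation, and its cohomology is a trivial connection. Hence, over $U$, the nontrivial composition factors of $H^r(\Omega^\bullet)$ occur in $H^r(\Omega^\bullet_+)$.

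Since $\gamma_r\notin\Z_{\leq0}$, \cite[Proposition 3.1]{AS} identifies $H^r(\Omega_+^\bullet)$ with the $(r-1)$-st relative de Rham cohomology of $\{g_\sigma\neq0\}$, twisted by $x_1^{\gamma_1}\cdots x_{r-1}^{\gamma_{r-1}}g_\sigma^{-\gamma_r}$. By the comparison theorem \cite[II.6]{D1}, the local system of the latter on $U$ is a summand of some $\LL_{\sigma,t}$.
\end{proof}

The proof of Proposition 2.2 uses an elementary lemma.

\begin{lemma}
Let $\rho_1,\dots,\rho_s$ be pairwise nonisomorphic irreducible complex representations of a group $\Gamma$, and let $m_1,\dots,m_s$ be positive integers. The classes in $H^1(\Gamma,\End\rho_j)$ of first-order deformations $\rho_j+\varepsilon D_j$ are determined by the function $\sum_jm_j\tr D_j$ on $\Gamma$.
\end{lemma}

\begin{proof}
By linearity we may suppose that this function vanishes. Extend the $D_j$ to derivations of $\C[\Gamma]$, and let $I$ be the kernel of the surjection $\C[\Gamma]\to\prod_j\End\rho_j$. For $x\in I$ and any $y$ we have
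\[ 0=\sum_jm_j\tr D_j(xy)=\sum_jm_j\tr\bigl(D_j(x)\rho_j(y)\bigr), \]
so $D_j(x)=0$. Thus $D_j$ is a derivation of the semisimple algebra $\C[\Gamma]/I$, and it is inner.
\end{proof}

\begin{proof}[Proof of Proposition $2.2$]
By the Lefschetz theorem we may replace $Y$ by an affine curve whose fundamental group $\Gamma$ surjects onto that of $Y$. Let $j:Y\to\bar Y$ be its smooth completion. Choose $M$ so that all eigenvalues of local monodromy of $\V$ are $M$-th roots of unity. Let $\T$ be the component containing $t$ of the Zariski closure of the group generated by $t$. It is a torsion translate of a subtorus, so its torsion points are dense.

{\it Step 1: Galois conjugates.} Let $k\subseteq\C$ be a finitely generated field over which all the geometric data are defined. Choose a prime $\ell$ and an isomorphism $\C\cong\bar\Q_\ell$ under which the coordinates of $t$ are $\ell$-adic units. Then $\mathbb K_t$, $\LL_t^{a,b}$ and $\V$ become lisse $\ell$-adic sheaves over $\bar k$. For $\psi\in{\rm Gal}(\bar k/k)$ we have $\psi^*\mathbb K_t\cong\mathbb K_{t^{\chi(\psi)}}$, where $\chi$ is the cyclotomic character or its inverse, according to conventions. Hence $\psi^*\V$ is a composition factor of $\LL^{a,b}_{t^{\chi(\psi)}}$. Its eigenvalues of local monodromy are again $M$-th roots of unity.

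The image of $\chi$ is open in $\hat\Z^\times$. It therefore contains all elements with $\ell$-component in $1+\ell^\nu\Z_\ell$ and other components $1$, for some $\nu$. Consequently the points $t^{\chi(\psi)}$ include $t\cdot t^{di}$ for some $d\geq1$ and all $i\in\Z$. Those that lie in $\T$ are thus Zariski dense in $\T$.

{\it Step 2: families.} The cohomology of a fiber of $X$, with coefficients in the universal character over $\T$, is computed by a finite complex of free $\mathcal O(\T)$-modules. On a dense open set $\T_1\subseteq\T$ it is locally free and commutes with base change. So the $\LL_u^{a,b}$, $u\in\T_1$, are the fibers of a representation of $\Gamma$ on a vector bundle. Take a composition series over the algebraic closure of $\C(\T)$ and spread it out. After shrinking $\T_1$, we obtain a connected finite \'etale cover $\T_2\to\T_1$ and representations $\V_1,\dots,\V_s$ of $\Gamma$ on vector bundles over $\T_2$ with the following properties.
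\begin{itemize}
\item The pullback of our representation to $\T_2$ has a filtration whose graded pieces are the $\V_i$, with multiplicities $m_i\geq1$.
\item At each $v\in\T_2$, the fibers $\V_{i,v}$ are irreducible and pairwise nonisomorphic.
\item For each $i$, the condition that all eigenvalues of local monodromy of $\V_{i,v}$ be $M$-th roots of unity holds for all $v$ or for no $v$. In the first case, the conjugacy classes of the local monodromies do not depend on $v$.
\end{itemize}
By Step 1 we can choose $\psi_0$ with $t^{\chi(\psi_0)}\in\T_1$. Then $\psi_0^*\V\cong\V_{i,v}$ for some $v$ and some $i$, and this $i$ falls under the first case. We fix it.

{\it Step 3: the family $\V_i$ is constant.} Let $v'\in\T_2$ lie over a torsion point $t'$, and put $\V'=\V_{i,v'}$. A tangent vector $\eta$ at $v'$ gives a first-order character $t'(1+\varepsilon\eta)$ and a deformation of $\V'$, with class $\kappa\in H^1(Y,\End\V')$. The local conjugacy classes are constant, so $\kappa$ dies on each inertia group. This means that
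\[ \kappa\in H^1(\bar Y,j_*\End\V'). \]

The character $t'(1+\varepsilon\eta)$ defines a lisse sheaf over $\bar\Q_\ell[\varepsilon]$. Let $k'/k$ be a finite extension whose Galois group fixes $t'$ and the isomorphism classes of $\V_{1,v'},\dots,\V_{s,v'}$. For $\psi\in{\rm Gal}(\bar k/k')$ we have
\[ \psi^*\LL^{a,b}_{t'(1+\varepsilon\eta)}\cong\LL^{a,b}_{t'(1+\varepsilon\chi_\ell(\psi)\eta)}, \]
where $\chi_\ell$ is the $\ell$-component of $\chi$. Comparing traces and using Lemma 2.4, we get
\begin{equation}
\psi^*\kappa=\chi_\ell(\psi)\,\kappa.
\end{equation}
Here the Galois action comes from the canonical descent of $\End\V'$ to $k'$, which exists because an isomorphism $\psi^*\V'\cong\V'$ is unique up to a scalar.

This descent is pure of weight $0$. Indeed, $t'$ is torsion, so $\mathbb K_{t'}$ becomes constant on a finite \'etale cover of $X$. Over a dense open subset of $Y$ that cover is good. The weight spectral sequence and semisimplicity then make $\V'$ a geometric direct summand of the degree-$w$ cohomology $\mathbb H$ of a smooth projective family, for some $w$. After enlarging $k'$, the sheaf $\End\V'$, acting on the $\V'$-isotypic part, is a subsheaf of $\End\mathbb H$ defined over $k'$, and $\End\mathbb H$ is pure of weight $0$.

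Spread out over a finitely generated ring with fraction field $k'$, and take a Frobenius element at a closed point with residue field $\mathbb F_q$. By \cite[3.2.3]{D5}, its eigenvalues on $H^1(\bar Y,j_*\End\V')$ have absolute value $q^{\pm1/2}$. But $\chi_\ell$ takes the value $q^{\pm1}$ on it. So (2.5) forces $\kappa=0$.

It follows that for each $\delta\in\Gamma$ the function $v\mapsto\tr(\delta\mid\V_{i,v})$ has zero differential at every point lying over a torsion point. Such points are dense in $\T_2$, so the function is constant. Thus all the $\V_{i,v}$ are isomorphic.

In particular, $\psi_0^*\V$ is a composition factor of $\LL_{t'}^{a,b}$ for some torsion point $t'$. Applying $\psi_0^{-1}$, which carries torsion points to torsion points, completes the proof.
\end{proof}

\section{Proof of Theorem 1.3}

We work in Andr\'e's semisimple Tannakian category of motives over $\C$, whose morphisms are the motivated correspondences. A motive is {\it of abelian type\/} if it lies in the Tannakian subcategory generated by abelian varieties. We use two results of \cite{An1}.
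\begin{itemize}
\item[(i)] In a smooth projective family over a connected base, a flat section of $R^{2i}\pi_*\Q(i)$ that is motivated at one point is motivated at every point \cite[Theorem 0.5]{An1}.
\item[(ii)] Hodge classes on abelian varieties, and hence in all motives of abelian type, are motivated \cite[Theorem 0.6.2]{An1}.
\end{itemize}

Outside a countable union of proper closed subvarieties of $Y$, each Hodge class on a power of $Z_y$ is fixed by a subgroup of finite index in $\pi_1(Y,y)$ (see \cite[7.5]{D4}, and \cite{CDK} for the algebraicity of the exceptional loci). Let $\xi$ be such a class. Repeating the $h_i$, we may assume that $\xi$ lies on $Z_y$ itself. Passing to a finite \'etale cover of $Y$, we may assume that $\xi$ extends to a flat section. The branch lifts to this cover, and the $h_i$ remain simplicial because the orders $w(b)$ are all multiplied by one positive integer.

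By the theorem of the fixed part \cite[4.1]{D2}, $\xi$ is a Hodge class on every fiber. By (i), it is enough to show that $\xi$ is motivated at one point of the branch. Theorem 1.3 therefore follows from the next result.

\begin{proposition}
Suppose that $Y=C$ is the curve of the branch. Then for all but finitely many $c\in C$, every Hodge class on $Z_c$ that is fixed by $\pi_1(C,c)$ is motivated.
\end{proposition}

We need to recognize motives of abelian type from a stratification. Gillet and Soul\'e \cite{GS} attach to each variety $S$ a complex of Chow motives that computes $\gr^WH_c^*(S)$. It is contravariant for proper maps, is compatible with products, and gives a distinguished triangle for each closed subvariety. Passing to Andr\'e's category and taking cohomology, we may regard the $\gr^W_mH^i_c(S)$ as motives. Say that $S$ is {\it of abelian type\/} if all of them are. For smooth projective $S$ this is the usual notion.

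The class of such varieties is closed under products. If $S'\subseteq S$ is closed and two of $S$, $S'$, $S\setminus S'$ are of abelian type, so is the third. By the K\"unneth formula, $S$ is of abelian type if $S\times\C^\times$ is. Finally, $S$ is of abelian type if a finite \'etale cover of it is, because pullback is injective on $H_c^*$ and strict for the weight filtration.

\begin{lemma}
Let $h$ be a nonzero Laurent polynomial over $\C$ whose exponents are affinely independent. Then $\{h=0\}$ is a smooth, possibly empty, hypersurface of the torus, and it is of abelian type.
\end{lemma}

\begin{proof}
Let $b_0,\dots,b_m$ be the exponents. The $b_i-b_0$ are part of a basis of a sublattice of finite index. So after an isogeny and a translation, the hypersurface becomes the product of a torus with
\[ \{y\in(\C^\times)^m\mid 1+y_1^d+\dots+y_m^d=0\} \]
for some $d$. This is smooth. Its complement in the projective Fermat hypersurface is a union of varieties of the same kind in fewer variables. Projective Fermat hypersurfaces are of abelian type, by the inductive construction of Shioda and Katsura \cite{SK}. The lemma follows by induction on $m$.
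\end{proof}

\begin{proof}[Proof of Proposition $3.1$]
Let $s$ be a rational function on $\bar C$ with a simple zero at $0$. Shrink $C$ so that $s$ is a unit on it, and put $C_0=C\cup\{0\}$. Write
\[ h_i=\sum_b u_b\,s^{w(b)}x^b,\qquad u_b\in\mathcal O(C_0),\quad u_b(0)\neq0. \]
Let $T=\prod_iT_i$ be the product of the tori of the $h_i$, and let $N_\R$ be its real space of cocharacters. On $N_\R\times\R_{\geq0}$ consider the functions
\[ \mu_i(v,z)=\min_b\,\bigl(\langle v,b\rangle+z\,w(b)\bigr), \]
where $b$ runs over the exponents of $h_i$.

Choose a smooth fan $\Sigma$ with support $N_\R\times\R_{\geq0}$ such that each $\mu_i$ is linear on each cone, the cones in $\{z=0\}$ refine the product of the fans defining $Z$, and the toric variety $P_\Sigma$ is projective over the $s$-line. Let $P$ be the pullback of $P_\Sigma$ to $C_0$. It is smooth, since $s$ is \'etale at $0$ and $P$ is a product over $C$.

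For a cone $\rho\in\Sigma$, let $B_i(\rho)$ be the set of exponents of $h_i$ that attain the minimum $\mu_i$ throughout $\rho$, and pick $b_i\in B_i(\rho)$. The functions $h_i/(s^{w(b_i)}x^{b_i})$, $1\leq i\leq e$, are regular on the chart of $\rho$. On overlaps they change by units, so they define a closed subscheme $\X\subseteq P$, projective over $C_0$. By nondegeneracy, $\X$ is smooth over $C$, and it maps birationally onto $Z$ on each fiber.

Now let $\rho\not\subseteq\{z=0\}$, so that its orbit $O_\rho$ lies over $0$. The homomorphism $T\to O_\rho$ is surjective, and the inverse image of $\X\cap O_\rho$ is
\[ \prod_{i=1}^e\Big\{x\in T_i\ \Big|\ \sum_{b\in B_i(\rho)}u_b(0)x^b=0\Big\}. \]
Each $B_i(\rho)$ is affinely independent, because $h_i$ is simplicial. By Lemma 3.2, this product is empty or smooth of codimension $e$, and it is of abelian type. A surjection of tori is a projection followed by an isogeny. Hence $\X\cap O_\rho$ has the same properties.

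It follows that $\X$ is smooth and is transversal to the toric strata over $0$. Let $\tilde\X_0$ be the disjoint union of the $\X\cap\bar O_\rho$, where $\rho$ runs over the rays not contained in $\{z=0\}$. Then $\tilde\X_0$ is smooth and projective and surjects onto the fiber $\X_0$. It is stratified by varieties of abelian type, so it is of abelian type.

Let $\bar\X$ be a smooth projective compactification of $\X$, let $c\in C$, and consider the morphisms of motives
\[ \beta_0:H^m(\bar\X)\to H^m(\tilde\X_0),\qquad \beta_c:H^m(\bar\X)\to H^m(\X_c). \]
A class killed by $\beta_0$ vanishes on $\X_0$, by \cite[8.2.7]{D3}. It then vanishes on a neighborhood of $\X_0$, hence on the nearby fibers, and hence on $\X_c$ by parallel transport. So the image of $\beta_c$ is a quotient of the image of $\beta_0$, and it is of abelian type.

By \cite[4.1.1]{D2}, the image of $\beta_c$ is the space of $\pi_1(C,c)$-invariants in $H^m(\X_c)$. An invariant Hodge class on $Z_c$ thus pulls back to a Hodge class in a motive of abelian type, which is motivated by (ii). Pushing forward along the birational map $\X_c\to Z_c$ recovers the original class.
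\end{proof}

\section{Application of results of N. Katz and Y. Andr\'e}

Katz's proof for a Gauss--Manin connection shows that vanishing $p$-curvature makes the Hodge filtration horizontal. For a single summand, one must also reach the summands that are Galois conjugate to it as local systems. Motivated classes make this possible.

\begin{proposition}
Let $Z\to Y$ be smooth and projective of pure relative dimension. Suppose that, for some $y\in Y$, every Hodge class on $Z_y\times Z_y$ is motivated. If an irreducible summand $\N$ of $\mathcal H=H^w_{\rm DR}(Z/Y)$ has vanishing $p$-curvature, then it has finite monodromy.
\end{proposition}

\begin{proof}
Let $\mathbb H$ be the $\Q$-local system underlying $\mathcal H$. It is semisimple, and the center of its endomorphism algebra is a product of number fields consisting of classes of type $(0,0)$ \cite[4.2.6, 4.2.8]{D2}. Let $K$ be the factor that acts nontrivially on $\N$, and let $\mathbb H'$ be the corresponding summand of $\mathbb H$. Let $\theta\neq0$ be an algebraic integer generating $K$, acting as zero on the other summands. For each embedding $\iota:K\to\C$, let $\mathcal H_\iota\subseteq\mathcal H$ be the eigenspace of $\theta$ for $\iota(\theta)$. One of these, say $\mathcal H_{\iota_0}$, is a sum of copies of $\N$ and so has vanishing $p$-curvature. We will show that the Kodaira--Spencer map vanishes on every $\mathcal H_\iota$.

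The class $\theta$ is motivated at $y$, and hence everywhere, by (i) of Section 3. Apply this at a point that is generic over a countable algebraically closed field of definition. There $\theta$ is a rational linear combination of classes ${\rm pr}_*(\zeta\cup*\zeta')$. Here $\zeta$ and $\zeta'$ are algebraic classes on the product of the square of the fiber with an auxiliary smooth projective variety, and $*$ is given in each degree by a Lefschetz isomorphism or its inverse. These data spread out over a smooth connected variety that dominates $Y$, and the resulting flat section is $\theta$. The vanishing of the Kodaira--Spencer map can be checked on that variety, so we replace $Y$ by it.

Choose a model of everything over a finitely generated ring $R\subseteq\C$, smooth over $\Z$. We may assume that the Hodge cohomology sheaves are locally free, that the Hodge spectral sequences degenerate, and that the Lefschetz maps are isomorphisms on Hodge cohomology. We may also assume that $R$ contains the ring of integers of the Galois closure $\tilde K$ of $K$, and that the $\iota(\theta)$ and their nonzero differences are units. Further denominators will be inverted as needed.

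Reduce modulo a closed point $\mathfrak p$ of characteristic $p$, and let $F$ be the absolute Frobenius of the reduction of $Y$. The inverse Cartier operator is an isomorphism
\[ \mathcal C^{-1}:F^*\gr_{\rm Hodge}\mathcal H\longrightarrow\gr_{\rm conj}\mathcal H, \]
where the right side is graded by the conjugate filtration. By Katz's formula \cite[Theorem 3.2]{K2}, it carries $F^*$ of the Kodaira--Spencer map, up to sign, to the map induced by the $p$-curvature.

We claim that $\theta$ preserves both filtrations and that $\mathcal C^{-1}$ intertwines $F^*\theta$ with $\theta$. The two filtrations and $\mathcal C^{-1}$ are compatible with pullback, cup product and the trace map, and hence with pushforward. The first Chern class of a line bundle is represented by logarithmic forms. It therefore lies in the appropriate step of both filtrations and is fixed by $\mathcal C^{-1}$. By the splitting principle the same holds for all Chern classes, and so for the classes $\zeta$ and $\zeta'$ once finitely many primes are inverted. The Lefschetz maps are isomorphisms that respect all these structures, up to a shift, so their inverses respect them too. This proves the claim.

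Fix $\iota$. On $F^*\gr_{\rm Hodge}\mathcal H_\iota$ the operator $F^*\theta$ acts by $\iota(\theta)^p$. Suppose that
\[ \iota(\theta)^p\equiv\iota_0(\theta)\pmod{\mathfrak p}. \]
Then $\mathcal C^{-1}$ maps $F^*\gr_{\rm Hodge}\mathcal H_\iota$ into $\gr_{\rm conj}\mathcal H_{\iota_0}$, where the $p$-curvature is zero. As $F$ is faithfully flat, the Kodaira--Spencer map of $\mathcal H_\iota$ vanishes modulo $\mathfrak p$. By the Chebotarev theorem, infinitely many primes of $\tilde K$ have a Frobenius element that carries $\iota$ to $\iota_0$. The closed points $\mathfrak p$ above these primes satisfy the congruence, and they are dense in ${\rm Spec}\,R$. So the Kodaira--Spencer map of $\mathcal H_\iota$ vanishes in characteristic zero.

Since this holds for every $\iota$, the Hodge filtration of $\mathbb H'$ is horizontal, and so is the Hodge metric. The monodromy group of $\mathbb H'$ then preserves both a lattice and a positive definite form. It is therefore finite.
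\end{proof}

\begin{proof}[Proof of Theorem $1.4$]
We first check that Theorem 1.3 applies to the families $Z_D$ of Section 2. Suppose that the $f_\sigma$ are simplicial along a branch. For $h_{\sigma,D}$, a set of minimizing exponents consists of $D$ times a minimizing set for $f_\sigma$, or the origin, or both. The first of these lies in a hyperplane missing the origin, so the whole set is affinely independent. Thus $h_{\sigma,D}$ is simplicial. Its face polynomials are simplicial as well, since a minimizing set on a face becomes a minimizing set for the whole polynomial when a large multiple of a normal vector of the face is added to $v$.

The identity map of $U$ reaches a cusp, so Theorem 1.3 applies to each $Z_D\to U$. Let $\Xi$ be the union over $D$ of the resulting exceptional sets. If $\phi$ reaches a cusp, Theorem 1.3 also applies to $Z_D\times_UY$. Under either hypothesis on $\phi$, therefore, for each $D$ there is a point $y\in Y$ such that all Hodge classes on all powers of the fiber of $Z_D$ at $\phi(y)$ are motivated.

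Now let $\mathcal W\in\langle\phi^*\M_\alpha\rangle$ have vanishing $p$-curvature. Each composition factor $\N$ of $\mathcal W$ has vanishing $p$-curvature, so it satisfies the conditions of Theorem 1.2 and hence (2.3). By Proposition 4.1, applied to $Z_D^k\times_UY$, the monodromy of $\N$ is finite. Since $\N$ is regular, its differential Galois group is finite.

The identity component of the differential Galois group of $\mathcal W$ is therefore unipotent. Grothendieck's conjecture is known when this component is solvable, by Andr\'e \cite{An2} and Bost \cite[Theorem 2.9]{Bo}. So the Galois group of $\mathcal W$ is finite. Katz's conjecture for $\phi^*\M_\alpha$ now follows from \cite[Theorem 10.2]{K3}, as recalled in Section 1. The assertions about $\M_\alpha$ are the case where $\phi$ is the identity.
\end{proof}

\begin{proof}[Proof of Corollary $1.5$]
The derivatives of a local solution span a quotient of $\M_\alpha\otimes\C(\lambda)$. Hence the connection spanned by $F$ and its derivatives is the generic fiber of an object of $\langle\M_\alpha\rangle$. If its $p$-curvature vanishes, its Galois group is finite by Theorem 1.4, and $F$ is algebraic. Conversely, if $F$ is algebraic, this connection is contained in a finite extension of $\C(\lambda)$, and so it has vanishing $p$-curvature.
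\end{proof}

\end{document}
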